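\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Fil}{Fil}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
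\numberwithin{equation}{section}

\begin{document}
\title{Counting nilpotent extensions by multi-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Gundlach's multi-invariant version of Malle's conjecture for every finite nilpotent group over every number field. No condition is imposed on the relative sizes of the bounds, and local conditions may be prescribed at finitely many places. The leading constant has the form predicted by Loughran and Santens.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a number field with absolute Galois group $\Gamma$, and let $G$ be a non-trivial finite group. Malle's conjecture \cite{Mal04} predicts how many extensions of $k$ with group $G$ have bounded discriminant. Up to a bounded factor, the discriminant is a monomial in finer invariants $\inv_1,\dots,\inv_m$, one for each way in which a prime can ramify tamely. Following a question of Ellenberg and Venkatesh \cite[Question 4.5]{EV05}, Gundlach proposed to bound these invariants separately.

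\begin{conjecture}[{\cite[Conjecture 1.5]{Gun22}}]\label{conj}
Fix $0<\delta<1$. There is a constant $C>0$ such that, as $X_1,\dots,X_m$ all tend to infinity,
\[
\#\{\varphi\in\Hom(\Gamma,G):\ \delta X_i<\inv_i(\varphi)\le X_i\text{ for all }i\}\sim C\,X_1\cdots X_m .
\]
\end{conjecture}

Gundlach settled the abelian case, and Shankar and Thorne \cite{ST24} proved a version for $S_3$ over $\QQ$. Hansen and Zanoli \cite{HZ25} obtained the asymptotic for $D_4$ over $\QQ$ when $\min_i X_i\gg(\log\max_{i\le3}X_i)^{A}$ with $A>111$. Hansen \cite{Han26} then treated $Q_8$ over $\QQ$ without such a restriction, and with a power saving. Both groups have nilpotency class two. For other orderings of nilpotent extensions we refer to Koymans and Pagano \cite{KP23}, and for the associated multiple Dirichlet series to Alberts and Bucur \cite{AB26}. Loughran and Santens \cite{LS24}, \cite[\S9]{LS26} have made predictions for the leading constant.

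In this paper we prove Conjecture \ref{conj} for all nilpotent $G$ and all $k$. Put $k'=k(\mu_{\exp G})$. Call $\varphi\colon\Gamma\to G$ \emph{admissible} if its restriction to the absolute Galois group of $k'$ is surjective. Equivalently, $\varphi$ cuts out a field with group $G$ that is linearly disjoint from $k'$.

\begin{theorem}\label{main}
Let $k$ be a number field, $G$ a non-trivial finite nilpotent group and $\varepsilon>0$. For all $X_1,\dots,X_m\ge2$,
\[
\#\{\varphi\text{ admissible}:\ \inv_i(\varphi)\le X_i\text{ for all }i\}
=\mathfrak c(k,G)\,X_1\cdots X_m\Big(1+O\big((\log\min_iX_i)^{-1+\varepsilon}\big)\Big).
\]
The constant $\mathfrak c(k,G)$ is positive and is given by \eqref{constant}. The implied constant depends only on $k$, $G$ and $\varepsilon$.
\end{theorem}

\begin{corollary}\label{cor1}
Conjecture \ref{conj} holds for every finite nilpotent group over every number field.
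\end{corollary}

\begin{corollary}\label{cor2}
The number of admissible $\varphi$ for which the product of the ramified primes has norm at most $X$ is asymptotic to $\mathfrak c'X(\log X)^{m-1}/(m-1)!$. Here $\mathfrak c'>0$ is given by \eqref{constant}, with $H_v=\Nm v$ also at wildly ramified places.
\end{corollary}

\begin{remark}
For $D_4$ over $\QQ$, Theorem \ref{main} removes the size hypothesis of \cite{HZ25}, provided that the fields containing $\sqrt{-1}$ are left out. They must be left out. For odd square-free $ab>1$, the $D_4$-field $\QQ(\sqrt{-1},\sqrt[4]{ab^3})$ has $\inv_3=ab$ in the numbering of \cite{HZ25}, and its other invariants equal $1$. By Kummer theory each such field comes from at most two pairs $(a,b)$ of positive integers. This gives $\gg X_3\log X_3$ fields, which exceeds the main term when $X_1X_2X_4=o(\log X_3)$.
\end{remark}

\begin{remark}
Our error term saves only a power of the logarithm. In the cases covered by \cite{HZ25} and \cite{Han26}, the error terms of those papers can be much smaller. We do not prove a power saving for general $G$.
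\end{remark}

The main step is Theorem \ref{average}, an average formula for the number of lifts of a homomorphism through a nilpotent kernel. Its main term has the shape of the Brauer spectral expansion of \cite{LS26}. To make an induction possible, we twist the count by arithmetic Chern--Simons invariants in the sense of Kim \cite{Kim15}. The induction alternates two operations. One is Poisson summation, as used by Wright \cite{Wri89} and by Alberts and O'Dorney \cite{AO21}; see Eichler \cite{Eic25} for a related duality with twists. The other is van der Corput differencing in the ramified primes, modelled on the treatment of nilsequences by Green and Tao \cite{GT12}. As in the work of Smith \cite{Smi17}, we average over products of short intervals of primes. The formula shows that the normalized count hardly depends on the largest $X_i$, so that these can be reduced until all the $\log\log X_i$ are comparable.

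Section \ref{sec2} defines the invariants and the constant. Section \ref{sec3} sets up twisted lifting problems, and Section \ref{sec4} proves two exact statements about them. The analytic input is collected in Section \ref{sec5}. We prove the average formula in Section \ref{sec6} and deduce the main results in Section \ref{sec7}. Section \ref{sec8} compares our constant with the predicted one.

\section{Multi-invariants for nilpotent extensions}\label{sec2}

From now on $G$ is nilpotent. Put $n=2|G|$ and $\ZZ_n=\prod_{\ell\mid n}\ZZ_\ell$, and let $\mu$ be the group of roots of unity of order dividing a power of $n$. We fix a compatible system of roots of unity. This identifies $\mu$ with $\ZZ[1/n]/\ZZ$, on which $\Gamma$ acts through the cyclotomic character $\chi\colon\Gamma\to\ZZ_n^\times$. Write $e(t)=e^{2\pi it}$ and $\widehat M=\Hom(M,\mu)$. Homomorphisms and cochains are continuous, cochains are normalized, and $C^j(H)$ means $C^j(H,\mu)$. A cochain on a quotient of $H$ is regarded as a cochain on $H$.

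Each place $v$ comes with an extension to $\bar k$, and hence with a decomposition group $\Gamma_v$. Let $e_v\colon H^2(\Gamma_v,\mu)\to\CC^\times$ be the exponential of the local invariant. For a finite set $T$ of places containing those that divide $n\infty$, let $\Gamma_T$ be the Galois group of the maximal extension unramified outside $T$. Since $\mu$ is divisible, local and global duality \cite[Chapters VII, VIII]{NSW} give
\begin{equation}\label{recip}
H^3(\Gamma_T,\mu)=H^3(\Gamma_v,\mu)=0,\qquad \prod_{v\in T}e_v(\beta)=1\quad\text{for }\beta\in H^2(\Gamma_T,\mu).
\end{equation}

For a prime $q\nmid n$, let $T_q$ be the quotient of $\Gamma_q$ by the prime-to-$n$ part of inertia. It has the same cohomology with coefficients in $\mu$ as $\Gamma_q$. It is generated by a Frobenius element $F_q$ and by the generator $\sigma_q$ of its inertia subgroup determined by our roots of unity.

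\begin{definition}[\cite{Gun22}]
The \emph{ramification types} $\cC_1,\dots,\cC_m$ are the orbits on $G\setminus\{1\}$ of conjugation together with the maps $x\mapsto x^u$, $u\in\chi(\Gamma)$. A prime $q\nmid n$ has type $\cC_i$ for $\varphi$ if $\varphi(\sigma_q)\in\cC_i$, and similarly for a tamely ramified prime dividing $n$. The invariant $\inv_i(\varphi)$ is the product of the norms of the primes of type $\cC_i$.
\end{definition}

Let $H$ be a profinite group with a character $\chi\colon H\to\ZZ_n^\times$. A \emph{tame pair} in $H$ is a pair $(x,y)$ such that $x\in\ker\chi$ generates a quotient of $\ZZ_n$ and $yxy^{-1}=x^u$, where $u=\chi(y)$. For $b\in C^2(H)$ put
\[
\partial b(x,y)=u^{-1}\Big(b(y,x)-b(x^u,y)-\sum_{0\le j<u}b(x^j,x)\Big),
\]
the sum being extended by continuity to $u\in\ZZ_n$. This function is locally constant. It vanishes if $b$ is a coboundary or $x=1$. If $b$ is a cocycle, then in the corresponding extension of $H$ by $\mu$ we have
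\begin{equation}\label{residue}
\tilde y\,\tilde x^{1/u}\,\tilde y^{-1}=\partial b(x,y)\cdot\tilde x
\end{equation}
for any lifts $\tilde x,\tilde y$. In that case $\partial b(x,\cdot)$ is a character of the stabilizer of $x$ for the action $y\cdot x=yx^{1/\chi(y)}y^{-1}$. With the appropriate sign convention for the local invariants, the tame residue formula reads $e_q(\beta)=e(\partial\beta(\sigma_q,F_q))$.

Let $\cB_G$ be the group of classes $b\in H^2(G\times\Gamma,\mu)$ that vanish on $\Gamma$ and satisfy $\partial b(x,y)=0$ whenever $x\in G$. We shall see that it is finite. Fix a finite set $S_0$ of places containing those that divide $n\infty$, and a set $\Psi\subseteq\prod_{v\in S_0}\Hom(\Gamma_v,G)$ stable under conjugation in each factor. Let $\Psi^{\Br}$ consist of the $(\psi_v)\in\Psi$ with $\prod_{v\in S_0}e_v(\psi_v^*b)=1$ for all $b\in\cB_G$. Put $H_v(\psi_v)=\Nm v$ if $\psi_v$ is ramified and tame at the finite place $v$, and $H_v(\psi_v)=1$ otherwise. Let $f_i(q)$ be the number of conjugacy classes in $\cC_i$ fixed by $x\mapsto x^{\Nm q}$. Define
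\begin{equation}\label{constant}
\mathfrak c(\Psi)=\frac{|G|\,|\cB_G|}{|\Hom(G,k^\times)|}
\sum_{\psi\in\Psi^{\Br}}\prod_{v\in S_0}\frac1{|G|H_v(\psi_v)}\cdot
\lim_{s\to1^+}(s-1)^m\prod_{q\notin S_0}\Big(1+\sum_{i=1}^m\frac{f_i(q)}{\Nm q^{s}}\Big).
\end{equation}
Each $f_i$ is a transitive permutation character, so the limit exists and is positive. We write $\mathfrak c(k,G)$ for $\mathfrak c(\Psi)$ when $\Psi$ is the whole product. It is positive because $\Psi^{\Br}$ then contains the trivial tuple. Theorem \ref{main} is therefore a special case of the following result.

\begin{theorem}\label{local}
For $X_1,\dots,X_m\ge2$, the number of admissible $\varphi$ with $(\varphi|_{\Gamma_v})_{v\in S_0}\in\Psi$ and $\inv_i(\varphi)\le X_i$ for all $i$ is
\[
\Big(\mathfrak c(\Psi)+O_{k,G,S_0,\varepsilon}\big((\log\min_iX_i)^{-1+\varepsilon}\big)\Big)X_1\cdots X_m .
\]
\end{theorem}

\begin{lemma}\label{adm}
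Let $N\subseteq G$ be generated by some of the $\cC_i$, and suppose that each of these types occurs for $\varphi$ at a prime not dividing $n$. Then $\varphi$ is admissible if and only if $\Gamma_{k'}\to G/N$ is surjective.
\end{lemma}
\begin{proof}
The group $H=\varphi(\Gamma_{k'})$ contains the inertia groups at these primes, so $H[G,G]\supseteq N$. If $HN=G$, then $H[G,G]=G$, and $H=G$ by nilpotency. The converse is clear.
\end{proof}

\section{Parameterizing lifts}\label{sec3}

\subsection{Cochains}
Let $H$ act on $\mu$ through $\chi$. For $g\in H$ and a cochain $f$ put $f^g(g_1,\dots,g_j)=g^{-1}f(gg_1g^{-1},\dots,gg_jg^{-1})$. We use the standard homotopy
\begin{equation}\label{homotopy}
f^g-f=dh_gf+h_gdf,\qquad
h_gf(g_1,\dots,g_j)=\sum_{i=0}^j(-1)^if(g_1,\dots,g_i,g^{-1},gg_{i+1}g^{-1},\dots,gg_jg^{-1}).
\end{equation}
For $b\in C^2(H)$ and commuting $z,x\in\ker\chi$ put $[z,x]_b=b(z,x)-b(x,z)$. This vanishes if $b$ is a coboundary.

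\begin{lemma}\label{shift}
Let $b\in C^2(H)$.
\begin{enumerate}[label=(\alph*)]
\item Let $(x,y)$ be a tame pair and let $z\in\ker\chi$ commute with $x$. If $db$ vanishes at $(y,x,z)$, $(y,z,x)$ and $(x^u,y,z)$, then $\partial b(x,yz)=\partial b(x,y)+[z,x]_b$.
\item Let $M,M'\subseteq\ker\chi$ be commuting normal subgroups, and suppose that $db\in C^3(H/M)$. Then $[\ ,\ ]_b$ is bilinear and $H$-equivariant on $M\times M'$. Moreover, the hypothesis on $db$ in (a) holds whenever $z$ or $x$ lies in $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Expanding $db$ gives, for $z,z'$ commuting with $x$,
\begin{align}
u\big(\partial b(x,yz)-\partial b(x,y)-[z,x]_b\big)&=db(y,x,z)-db(y,z,x)-db(x^u,y,z),\notag\\
[z,x]_b+[z',x]_b-[zz',x]_b&=db(z,z',x)-db(z,x,z')+db(x,z,z').\label{shuffle}
\end{align}
The first identity proves (a). In (b), $db$ vanishes at any triple with an entry in $M$. Bilinearity then follows from \eqref{shuffle} and equivariance from \eqref{homotopy}.
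\end{proof}

\begin{lemma}\label{cross}
Let $H_1,H_2\to\Delta$ be surjections with kernels $M_1,M_2\subseteq\ker\chi$, and put $H=H_1\times_\Delta H_2$. The complex $Q=C^\bullet(H)/(C^\bullet(H_1)+C^\bullet(H_2))$ has $H^0(Q)=H^1(Q)=0$, and $b\mapsto[\ ,\ ]_b$ identifies $H^2(Q)$ with the group of equivariant bilinear pairings $M_1\times M_2\to\mu$.
\end{lemma}
\begin{proof}
Since $C^\bullet(H_1)\cap C^\bullet(H_2)=C^\bullet(\Delta)$, the complex $Q$ is the total cofibre of the square formed by the cochain complexes of the four groups. The Hochschild--Serre construction over $\Delta$ gives a spectral sequence $H^i(\Delta,\mathcal H^j)\Rightarrow H^{i+j}(Q)$, where
\[
\mathcal H^j=H^j(M_1\times M_2,\mu)\big/\big(H^j(M_1,\mu)+H^j(M_2,\mu)\big).
\]
By the K\"unneth formula $\mathcal H^0=\mathcal H^1=0$, and the commutator identifies $\mathcal H^2$ with the bilinear pairings.
\end{proof}

\subsection{Lifting problems}
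\begin{definition}
A \emph{lifting problem} consists of
\begin{enumerate}[label=(\roman*)]
\item a profinite group $E$ with a character $\chi\colon E\to\ZZ_n^\times$ of finite kernel;
\item a normal subgroup $N\subseteq\ker\chi$ of order dividing a power of $n$, such that some iterated commutator $[N,E,\dots,E]$ is trivial;
\item a cocycle $\omega\in C^3(E)$, called the \emph{twist};
\item a finite set $S$ of places containing those that divide $n\infty$, and a surjection $\pi\colon\Gamma_S\to\Delta:=E/N$ compatible with $\chi$.
\end{enumerate}
\end{definition}

Let $H$ be $\Gamma_v$, or $\Gamma_T$ with $T\supseteq S$. A \emph{point} over $H$ is a pair $(\varphi,\beta)$, where $\varphi\colon H\to E$ lifts $\pi$ and $\beta\in C^2(H)/dC^1(H)$ satisfies $d\beta=\varphi^*\omega$. By \eqref{recip} every lift underlies a point, and $\beta$ is unique up to $H^2(H,\mu)$. The conjugate of this point by $\nu\in N$ is $(\nu\varphi\nu^{-1},\beta+\varphi^*h_\nu\omega)$.

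A \emph{weight} at $v$ is a function $w_v$ on the points over $\Gamma_v$ that is invariant under conjugation by $N$ and satisfies
\[
w_v(\varphi,\beta+\beta')=e_v(\beta')\,w_v(\varphi,\beta)\qquad\text{for }\beta'\in H^2(\Gamma_v,\mu).
\]
For $q\notin S$, the \emph{unramified weight} is $0$ at ramified lifts and $1$ at points inflated from the unramified quotient of $\Gamma_q$.

A \emph{Frobenian weight} is a locally constant function $w$ on the tame pairs $(x,y)\in N\times E$ with the following two properties. First, for every $q\notin S$ and every extension of $q$ to $\bar k$, the formula
\[
w_q(\varphi,\beta)=w\big(\varphi(\sigma_q),\varphi(F_q)\big)\,e\big(\partial\beta(\sigma_q,F_q)\big)
\]
defines a weight that does not depend on the choice of $F_q$. Second, all $x$ occurring in the support of $w$ have the same normal closure $N_w$ in $E$.

Given weights at the places of a finite set $T\supseteq S$, the quantity of interest is
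\[
\Sigma=\sum_{\varphi\colon\Gamma_T\to E}\ \prod_{v\in T}w_v(\varphi,\beta).
\]
Here $\varphi$ runs over the lifts of $\pi$, and by \eqref{recip} the choice of the global cochain $\beta$ is immaterial.

To describe its expected value, put $E_S=E\times_\Delta\Gamma_S$, and view lifts as maps to $E_S$. Let $\cB$ be the set of $b\in C^2(E_S)$ with $db=\omega$, modulo coboundaries and cocycles on $\Gamma_S$. Define
\[
\widehat w_v(b)=\frac1{|N|}\sum_{\varphi\colon\Gamma_v\to E}w_v(\varphi,\varphi^*b),\qquad
\cM=\frac{|N|}{|\widehat N^{\Gamma}|}\sum_{b\in\cB}\ \prod_{v\in T}\widehat w_v(b).
\]
As $H^3(\Gamma_S,\mu)=0$, the set $\cB$ is empty or a torsor under $H^2(C^\bullet(E_S)/C^\bullet(\Gamma_S))$. This group has order at most $|H^1(\Gamma_S,\widehat N)|\,|H^2(N,\mu)|$.

By (ii), $N$ has a filtration whose quotients are central in $E$ and of prime order. Class field theory and Kummer theory therefore show that there are $O(1)$ lifts over each $\Gamma_v$, and that
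\begin{equation}\label{trivial}
\#\{\text{lifts over }\Gamma_T\},\quad|\cB|,\quad|H^1(\Gamma_T,\widehat W)|\ \le\ e^{O(|T|)}
\end{equation}
for every abelian subquotient $W$ of $N$ stable under $E$, on which $N$ acts trivially.

Two operations leave $\Sigma$ and $\cM$ unchanged.

\emph{Enlarging $\Delta$.} If $\pi$ factors through a surjection $\Gamma_S\to\Delta^+$ with $\Delta^+\to\Delta$ of finite kernel, replace $E$ by $E\times_\Delta\Delta^+$. Since $\Delta$ is finitely presented, there are only finitely many $\Delta^+\to\Delta$ with a kernel of given order, up to isomorphism.

\emph{Changing the twist.} Let $B\in C^2(E)$ and $\gamma\in C^2(\Gamma_S)$, with $d\gamma\in C^3(\Delta)$. Replace $\omega$ by $\omega-dB-d\gamma$, and $w_v$ by $(\varphi,\beta)\mapsto w_v(\varphi,\beta+\varphi^*B+\gamma)$. This is again a weight by \eqref{homotopy}. A Frobenian weight is multiplied by $e(\partial B(x,y))$.

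Put $R=\ker\pi$. Call $b\in\cB$ \emph{rigid} if $[R,N]_b=0$.

\begin{lemma}\label{rigid}
The rigid classes are those of the form $B+\gamma$, with $B\in C^2(E)$, $\gamma\in C^2(\Gamma_S)$ and $d\gamma=\omega-dB\in C^3(\Delta)$. They correspond bijectively to a finite set of classes $B$ that depends only on $(E,N,\chi,\omega)$. Every $b\in\cB$ becomes rigid after enlarging $\Delta$ by a kernel of order at most $|N|$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{cross} to $E\times_\Delta\Gamma_S$. It shows that the rigid classes correspond to the $B$ with $\omega-dB\in C^3(\Delta)$, taken modulo $C^2(\Delta)+dC^1(E)$; a suitable $\gamma$ exists by \eqref{recip}. There are at most $|H^1(\Delta,\widehat N)|\,|H^2(N,\mu)|$ such classes. For the last claim, replace $R$ by the kernel of the map $R\to\widehat N$ defined by $[\ ,\ ]_b$.
\end{proof}

If $b=B+\gamma$ is rigid and $q\notin S$, then the unramified weight has $\widehat w_q(b)=1$, and a Frobenian weight has
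\begin{equation}\label{what}
\widehat w_q(b)=\frac1{|N|}\sum_{(x,y):\ y\mapsto\pi(F_q)}w(x,y)\,e(\partial B(x,y)).
\end{equation}

\section{Counting lifts}\label{sec4}

Let $W$ be a subgroup of the centre of $N$ that is normal in $E$. Put $\bar E=E/W$ and $\bar N=N/W$, and suppose that $\omega\in C^3(\bar E)$. Choose $\alpha\in C^1(E,W)$ with $\alpha(zg)=z+\alpha(g)$ for $z\in W$. Then $\theta=d\alpha$ is a cocycle on $\bar E$.

Given $f\in Z^1(\Gamma_S,\widehat W)$, enlarge $\Delta$ so that $f$ factors through it. We obtain a lifting problem with group $\bar E$, twist $\omega-\theta\cup f$ and weights
\[
\bar w_v(\bar\varphi,\beta)=\frac1{|W|}\sum_{\varphi\mapsto\bar\varphi}w_v(\varphi,\beta+\varphi^*\alpha\cup f).
\]
If $w_v$ comes from a Frobenian weight, then so does $\bar w_v$. Let $\Sigma_f$ and $\cM_f$ be the sums attached to this problem.

\begin{lemma}\label{poisson}
Suppose that the weights at $T\setminus S$ are Frobenian, that they satisfy $w(x,yz)=w(x,y)$ for $z\in W$, and that their subgroups $N_w$ generate $N$. Then
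\[
\Sigma=\frac{|W|}{|\widehat W^\Gamma|}\sum_{f\in H^1(\Gamma_S,\widehat W)}\Sigma_f,\qquad
\cM=\frac{|W|}{|\widehat W^\Gamma|}\sum_{f\in H^1(\Gamma_S,\widehat W)}\cM_f .
\]
\end{lemma}
\begin{proof}
Fix a lift $\bar\varphi\colon\Gamma_T\to\bar E$ and put $\vartheta=\bar\varphi^*\theta$. The lifts $\varphi$ of $\bar\varphi$ correspond, by $a=\varphi^*\alpha$, to the cochains $a$ with $da=\vartheta$. The same holds locally. For functions $u_v$ on the local cochains that are invariant under coboundaries, we claim that
\begin{equation}\label{PT}
\sum_{da=\vartheta}\ \prod_{v\in T}u_v(a)=\frac{|W|}{|\widehat W^\Gamma|}\sum_{f\in H^1(\Gamma_T,\widehat W)}\ \prod_{v\in T}\frac1{|W|}\sum_{da_v=\vartheta}u_v(a_v)\,e_v(a_v\cup f-\epsilon_f),
\end{equation}
where $\epsilon_f\in C^2(\Gamma_T)$ satisfies $d\epsilon_f=\vartheta\cup f$.

If $\vartheta$ is a coboundary, we may take $\vartheta=0$. Then \eqref{PT} is Poisson summation for the Poitou--Tate sequence, with the constant supplied by the Greenberg--Wiles formula \cite[(8.6.10), (8.7.9)]{NSW}. If $\vartheta$ is non-trivial at some $v$, both sides vanish. Otherwise $\vartheta$ is a non-zero locally trivial class, and the left side vanishes. Translating $f$ by a locally trivial class $f_0$ multiplies the right side by the exponential of Tate's pairing of $\vartheta$ and $f_0$. This pairing is perfect \cite[I.4.10]{Mil06}, so the right side vanishes too.

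Apply \eqref{PT} to the weights, which are invariant under conjugation by $W$, and sum over $\bar\varphi$. This gives the formula for $\Sigma$, but with $f$ running over $H^1(\Gamma_T,\widehat W)$. At $q\in T\setminus S$ the weight is invariant under unramified cocycles, whose annihilator consists of the unramified classes. Hence the $f$ ramified at such a $q$ contribute nothing.

We turn to $\cM$. If $[W,N]_b\ne0$, then by Lemma \ref{shift}(b) there is a $q\in T\setminus S$ with $[W,x]_b\neq0$ for all $x$ in the support of its weight. The substitutions $y\mapsto yz$ and Lemma \ref{shift}(a) give $\widehat w_q(b)=0$.

Now suppose that $[W,N]_b=0$. We use the exact sequence
\[
0\to H^1(\bar E_S,\widehat W)\to H^2\big(C^\bullet(E_S)/C^\bullet(\bar E_S)\big)\to H^2(W,\mu),
\]
whose first map is $f\mapsto\alpha\cup f$. The restriction of $b$ to $W$ is symmetric, hence a coboundary. So $b=\bar b+\alpha\cup f$ up to a coboundary, with $\bar b\in C^2(\bar E_S)$ and a unique class $f$. Since $[z,\nu]_b=\langle z,f(\nu)\rangle$ for $\nu\in N$, this class lies in $H^1(\Gamma_S,\widehat W)$. Conversely, each $\bar b$ occurring in $\cM_f$ gives such a $b$, with the same local factors.

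For fixed $f$, the fibres of $\bar b\mapsto b$ are torsors under the kernel of the last map in the exact sequence
\[
0\to\widehat{\bar N}{}^\Gamma\to\widehat N^\Gamma\to\widehat W^\Gamma\to
H^2\big(C^\bullet(\bar E_S)/C^\bullet(\Gamma_S)\big)\to H^2\big(C^\bullet(E_S)/C^\bullet(\Gamma_S)\big).
\]
They therefore have size $|\widehat W^\Gamma|\,|\widehat{\bar N}{}^\Gamma|/|\widehat N^\Gamma|$, and the formula for $\cM$ follows.
\end{proof}

When $E=A\rtimes\Delta$ with $N=A$ abelian, a lift is the same as a cocycle $a$ with values in $A$. We also write $a$ for the tautological cocycle on $E$.

\begin{lemma}\label{linear}
Suppose that $E=A\rtimes\Delta$ and $\omega=a\cup\theta$ with $\theta\in Z^2(\Delta,\widehat A)$. If $\Sigma\ne0$, then $\theta$ is a coboundary on $\Gamma_T$.
\end{lemma}
\begin{proof}
By \eqref{homotopy}, conjugation by $-\nu\in A$ sends $(a,\beta)$ to $(a+d\nu,\beta+\nu\cup\theta)$. No $w_v$ is identically zero, so $e_v(\nu\cup\theta)=1$ for all $\nu\in A^{\Gamma_v}$. By local duality, $\theta$ is trivial at every $v\in T$.

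Let $(a_0,\beta_0)$ be a point over $\Gamma_T$ with $a_0=d\nu_v$ on $\Gamma_v$ for all $v\in T$. The substitution $(a,\beta)\mapsto(a+a_0,\beta+\beta_0)$ multiplies $\Sigma$ by $\prod_ve_v(\beta_0-\nu_v\cup\theta)$, so this product is $1$. It is the exponential of Tate's pairing of $a_0$ and $\theta$, up to sign. The pairing is perfect, and the lemma follows.
\end{proof}

\section{Analytic lemmas}\label{sec5}

We use a theorem of Lemke Oliver and Smith. Let $D_M$ be the absolute discriminant of $M$. They call a non-trivial finite Galois extension $M/k$ \emph{$\epsilon$-bad} if $\Gal(M/k)$ has a faithful irreducible character $\psi$ with
\[
\Big|\sum_{\Nm q\le y}\psi(q)\Big|\ge\frac y{\log y}\exp\big(-c(\epsilon)\sqrt{\log y}\big)
\quad\text{for some}\quad y\ge(\log D_M)^{2+[M:k]/2\epsilon}.
\]
Here $\psi(q)=0$ at ramified primes, and $c(\epsilon)=\min(\sqrt\epsilon/18,\ 1/(29\sqrt{[k:\QQ]}))$.

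\begin{lemma}[{\cite[\S1.2]{LOS24}}]\label{LOS}
For $d_0\ge2$ there is a constant $C=C(k,d_0)$ such that, for all $0<\epsilon<1$ and $D\ge3$, the number of $\epsilon$-bad extensions of degree at most $d_0$ with $D_M\le D$ is at most $D^{\epsilon(1+C/\sqrt{\log\log D})}(\log D)^C$.
\end{lemma}

Let $r$ be a large integer and $\mathcal E$ a set of primes, to be chosen. A prime is \emph{good} if it is not in $\mathcal E$ and has norm at most $\exp(e^r)$. A \emph{block} is the set of good primes with norm in $(y,(1+e^{-r^3})y]$, where $\exp(r^{12})\le y\le\frac12\exp(e^r)$. A \emph{random prime} in a block is a uniformly chosen prime, together with an extension to $\bar k$ chosen by Haar measure.

\begin{lemma}\label{cheb}
For each large $r$ one can choose $\mathcal E$ and a character $\chi_1$ of $\Gamma$ with $\chi_1^2=1$ such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item The primes in $\mathcal E$ have norm greater than $e^{r^3}$, and at most $y^{1/2}$ of them have norm at most $y$. Each block contains at least $e^{r^3}$ primes.
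\item The set $S_1$ of primes ramified in $\chi_1$ has at most $r^2$ elements, all of norm at most $e^{r^3}$.
\item Each block has a number $\kappa\in[0,1]$ with the following property. Let the finite primes in $S$ be those of $S_1$ and at most $r^2$ further good primes. Let $g\colon\Gamma_S\to\CC$ satisfy $|g|\le1$ and factor through a quotient of order at most $d_0$. Then for a random prime $q$ in the block,
\[
\EE\,g(F_q)=\int_{\Gamma_S}g\cdot(1-\kappa\chi_1)+O_{d_0}(e^{-r^3}).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to treat a fixed $d_0$ and all $r\ge r_0(d_0)$, since we may then let $d_0$ grow slowly with $r$.

Consider the $r^{-3}$-bad extensions of degree at most $d_0$ with at most $2r^2$ ramified primes. Let $\mathcal E$ consist of the primes of norm greater than $e^{r^3}$ that occur as a ramified prime of largest norm in one of them. If this norm is at most $y$, then $\log D_M\ll r^2\log y$. By Lemma \ref{LOS} there are at most $y^{O(1/r)}(r\log y)^{O(1)}$ such primes. This proves the first part of (a). The prime ideal theorem now shows that a block has $\sim e^{-r^3}y/\log y$ elements.

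We also use the effective Chebotarev theorem \cite{LO77,Sta74}. For a non-trivial irreducible character $\psi$ of $\Gal(M/k)$, with $[M:k]\le d_0$ and $\log y\ge10[M:\QQ](\log D_M)^2$, it gives
\[
\sum_{\Nm q\le y}\psi(q)=-\mathrm{Li}(y^{\beta})+O\big(ye^{-c_0\sqrt{\log y}}\big)
\]
with $c_0=c_0(k,d_0)>0$. The first term is present only if $L(s,\psi)$ has a real zero $\beta>1-1/(4\log D_M)$. The function $\zeta_M$ has at most one such zero, counted with multiplicity, and it belongs to a character with $\psi^2=1$.

Among the quadratic characters ramified at no more than $2r^2$ primes, all of norm at most $e^{r^3}$, at most one has a real zero $\beta>1-r^{-6}$. Indeed, the compositum of two of them has $\log D_M\ll r^5$. Let $\chi_1$ be this character if it exists and has at most $r^2$ ramified primes. Otherwise put $\chi_1=1$.

Let $\psi\ne1,\chi_1$ be an irreducible character of a quotient as in (c), and let $M$ be the field cut out by $\psi$. We claim that
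\[
\sum_{\Nm q\le y}\psi(q)\ll e^{-r^4}y/\log y\qquad\text{for }y\ge\exp(r^{12}).
\]
If $M$ has a ramified prime of norm greater than $e^{r^3}$, then $M$ is not $r^{-3}$-bad, and the claim holds because $\log D_M\ll r^2e^r$. Otherwise $\log D_M\ll r^5$, and the effective Chebotarev theorem gives the claim. If $\chi_1\neq1$, that theorem also shows that the mean of $\chi_1$ on a block is at most $e^{-r^3}$. Take $\kappa=\max(0,-\EE\chi_1(q))$, average $g$ over conjugation, and expand it in irreducible characters.
\end{proof}

\begin{lemma}\label{ideals}
Let $D$ be the product of the norms of the finite primes in $S$. Let $\psi_1,\dots,\psi_j$ be characters of a quotient of $\Gamma_S$ of bounded order, each of them zero or induced from a linear character. Consider
\[
Z(s_1,\dots,s_j)=\prod_q\Big(a_{q,0}+\sum_{i=1}^j\frac{a_{q,i}}{\Nm q^{s_i}}\Big),
\]
where the $a_{q,i}$ are bounded, and $a_{q,0}=1$ and $a_{q,i}=\psi_i(F_q)$ for $q\notin S$. There are $C,\delta>0$ such that the sum of the coefficients of $Z$ with $i$-th index at most $X_i$ is
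\[
\big(\varrho+O(D^C(\min_iX_i)^{-\delta})\big)X_1\cdots X_j,\qquad \varrho=\lim_{s\to1^+}(s-1)^jZ(s,\dots,s).
\]
Moreover, $\varrho=0$ unless every $\psi_i$ contains the trivial character.
\end{lemma}
\begin{proof}
We have $Z=Z_0\prod_iL(s_i,\psi_i)$, where $Z_0$ converges absolutely for $\Re s_i\ge3/4$, with absolute sum $\ll D^{O(1)}$. Each $L(s,\psi_i)$ is $1$ or a Hecke $L$-function of conductor $\ll D^{O(1)}$. By Perron's formula and the convexity bound, its coefficients up to $x$ sum to $x\operatorname{Res}_{s=1}L(s,\psi_i)+O(D^{O(1)}x^{1-\delta})$ for some $\delta\le1/4$. The residue is $\ll D^{O(1)}$. Convolving with $Z_0$ gives the result.
\end{proof}

\section{Averaging over the ramified primes}\label{sec6}

\begin{definition}\label{family}
A \emph{family} consists of the following data, for each $r$ in an infinite set of integers.
\begin{enumerate}[label=(\roman*)]
\item A lifting problem in which $(E,N,\chi,\omega)$ does not depend on $r$. The set $S$ consists of $S_1$ and $O(r)$ further places, its finite primes are good, and $\chi_1$ factors through $\pi$. Uniformly bounded weights are given at the places of $S$.
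\item A set $\mathcal I$ of $O(r)$ indices, and for each $i\in\mathcal I$ a block and a Frobenian weight $w_i$. The $w_i$ are uniformly bounded and factor through a fixed finite quotient of $E$. We write $N_i=N_{w_i}$.
\end{enumerate}
We require that $\mathcal I$ contain $J$ disjoint subsets $I$ with $\prod_{i\in I}N_i=N$, where $J\to\infty$ with $r$.
\end{definition}

A quantity is \emph{negligible} if it is $O_K(e^{-Kr^2})$ for every $K$. Choose independent random primes $q_i$ in the blocks, put the weight $w_i$ at $q_i$, and form $\Sigma$ and $\cM$ with $T=S\cup\{q_i\}$. By \eqref{trivial} both are at most $e^{O(r^2)}$ in absolute value. The probability that two $q_i$ coincide, or that one lies in $S$, is negligible. We set $\Sigma=\cM=0$ in that event.

\begin{theorem}\label{average}
For every family, $\EE\Sigma-\EE\cM$ is negligible.
\end{theorem}

\begin{lemma}\label{onlyrigid}
For every family, up to a negligible error,
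\[
\EE\cM=\frac{|N|}{|\widehat N^\Gamma|}\sum_{b\text{ rigid}}\ \prod_{v\in S}\widehat w_v(b)\prod_{i\in\mathcal I}\EE\,\widehat w_{q_i}(b).
\]
\end{lemma}
\begin{proof}
By independence this holds with the sum taken over all $b\in\cB$. By Lemma \ref{rigid} and \eqref{what}, $\widehat w_{q_i}(b)=g_i(F_{q_i})$ for a function $g_i$ on a quotient of $\Gamma_S$ of bounded order. If $b$ is not rigid, there is an $i$ with $[R,x]_b\ne0$ for all $x$ in the support of $w_i$. For $\rho\in R$ we have $w_i(x,y\rho)=w_i(x,y)$ and $\partial b(x,y\rho)=\partial b(x,y)+[\rho,x]_b$. So $g_i$ has mean zero on every coset of $R$. Since $\chi_1$ is trivial on $R$, Lemma \ref{cheb} shows that $\EE g_i(F_{q_i})$ is negligible. There are $e^{O(r^2)}$ classes $b$.
\end{proof}

We prove Theorem \ref{average} by contradiction. Call a quantity \emph{large} if its absolute value is at least $e^{-Kr^2}$ for some fixed $K$. Call a family a \emph{counterexample} if $\EE\Sigma-\EE\cM$ is large. We pass to infinite subfamilies without comment. Thus a datum with finitely many possible values may be taken independent of $r$. If a sum of $e^{O(r^2)}$ terms is large, then so is one of its terms. In a counterexample, $\EE\Sigma$ or $\EE\cM$ is large.

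A counterexample remains one under each of the following operations.
\begin{enumerate}[label=(\alph*)]
\item Enlarging $\Delta$ by a bounded kernel, or changing the twist with $B$ and $d\gamma$ independent of $r$.
\item Adding $O(r)$ good primes to $S$, with unramified weights. This changes $\EE\Sigma$ negligibly, and also $\EE\cM$ by Lemmas \ref{rigid} and \ref{onlyrigid}.
\item Writing each $w_i$ as a sum of boundedly many Frobenian weights, expanding, and keeping a suitable term.
\end{enumerate}
By (c) we always assume that the $x$ in the support of $w_i$ lie in a single conjugacy class of $N$, with representative $x_i$.

If $\EE\Sigma$ is large, we may also assume that $E\to\Delta$ has a section. Indeed, some choice of the $q_i$ admits a lift $\varphi$. We add these primes to $S$ and enlarge $\Delta$ to the image of $\varphi$.

\subsection{Differencing}
Put
\[
E'=E\times_\Delta E,\qquad N'=\{(\nu,\nu')\in N\times N:\nu\equiv\nu'\bmod[N,N]\},\qquad \omega'=\mathrm{pr}_1^*\omega-\mathrm{pr}_2^*\omega .
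\]
Then $\Delta'=E'/N'$ is an extension of $\Delta$ by $N^{\mathrm{ab}}$. Two weights $w,\tilde w$ at the same place define the weight
\[
\big((\varphi,\tilde\varphi),\beta-\tilde\beta\big)\longmapsto w(\varphi,\beta)\,\overline{\tilde w(\tilde\varphi,\tilde\beta)}.
\]

Let $I\subset\mathcal I$ have bounded size, with $\prod_{i\in I}N_i=N$. Take primes $p_i,\tilde p_i$ in the blocks with $i\in I$, all distinct and outside $S$, and put $S'=S\cup\{p_i,\tilde p_i\}$. Let $\pi'\colon\Gamma_{S'}\to\Delta'$ be a surjective lift of $\pi$. These choices define a \emph{differenced family}, with data $(E',N',\omega',S',\pi')$ and index set $\mathcal I\setminus I$. Its weights $w'$ are as follows. At $v\in S$ and at the indices outside $I$, pair the given weight with itself. At $p_i$, pair $w_i$ with the unramified weight. At $\tilde p_i$, do the same in the opposite order. The conditions of Definition \ref{family} hold, because elements $(x_i,x_i)$ normally generate $N'$ in $E'$ whenever the $x_i$ normally generate $N$ in $E$.

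\begin{lemma}\label{vdC}
If $\EE\Sigma$ is large, then there is a differenced family with $\EE\Sigma'$ large. If Theorem \ref{average} holds for it, then it has a rigid class $b=B+\gamma$ such that $\widehat{w'}_{p_i}(b)\ne0$ for $i\in I$ and $\EE\,\widehat{w'}_{q_i}(b)$ is large for $i\notin I$.
\end{lemma}
\begin{proof}
Write $\mathbf p$ for the primes with index in $I$ and $\mathbf q$ for the others. By Cauchy--Schwarz,
\[
|\EE\Sigma|^2\le\EE_{\mathbf p,\tilde{\mathbf p}}\,\EE_{\mathbf q}\,\Sigma(\mathbf p,\mathbf q)\overline{\Sigma(\tilde{\mathbf p},\mathbf q)} .
\]
Coincidences between the primes contribute negligibly. So the inner mean is large for some $\mathbf p,\tilde{\mathbf p}$ consisting of distinct primes.

The product is a sum over homomorphisms $(\varphi,\tilde\varphi)$ to $E'$. In a non-zero term, $\varphi(\sigma_{q_i})$ and $\tilde\varphi(\sigma_{q_i})$ are conjugate in $N$. The induced map $\pi'$ to $\Delta'$ therefore factors through $\Gamma_{S'}$. Its image contains the classes of the $(x_i,1)$ with $i\in I$. These generate $N^{\mathrm{ab}}$ as a $\Delta$-module, so $\pi'$ is surjective. There are $e^{O(r^2)}$ possibilities for $\pi'$, and the terms with a given $\pi'$ sum to $\Sigma'$. This proves the first claim. The second follows from Lemma \ref{onlyrigid}.
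\end{proof}

\subsection{Proof of Theorem \ref{average}}
We use induction on the nilpotency class $c$ of $N$. If $N=1$, then there is one lift and one class $b$, and $\Sigma=\cM$. Let $c\ge1$ and assume the theorem for smaller class. Let $W$ be the last non-trivial term of the lower central series of $N$.

\medskip\noindent\textbf{Step 1: reduced families.}
Call a family \emph{reduced} if there is a subgroup $W_0$ of the centre of $N$, normal in $E$, such that $N/W_0$ has class less than $c$, $\omega\in C^3(E/W_0)$, and $w_i(x,yz)=w_i(x,y)$ for all $i$ and all $z\in W_0$. Lemma \ref{poisson} expresses $\EE\Sigma-\EE\cM$ through $e^{O(r^2)}$ families of smaller class. Their groups and twists range over a finite list. Hence a reduced family is not a counterexample.

\medskip\noindent\textbf{Step 2: large main terms.}
Suppose that $\omega\in C^3(E/W)$. Twisting a local lift by an unramified $W$-valued cocycle commutes with conjugation by $N$, and replaces $y$ by $yz$ with $z\in W$. By (c) we may therefore arrange that the weights are \emph{pure}, meaning that
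\[
w_i(x,yz)=e(t_i(z))\,w_i(x,y)\qquad(z\in W)
\]
for homomorphisms $t_i\colon W\to\QQ/\ZZ$. Suppose that some $B_1\in C^2(E)$ satisfies
\begin{equation}\label{cancel}
\omega-dB_1\in C^3(E/W),\qquad t_i(z)+[z,x_i]_{B_1}=0\quad\text{for all }i\in\mathcal I,\ z\in W.
\end{equation}
By Lemma \ref{shift}, changing the twist by $B_1$ then gives a reduced family.

We claim: \emph{a counterexample with $\EE\cM$ large yields a counterexample with $\omega=0$, pure weights and $\EE\Sigma$ large.} By Lemma \ref{onlyrigid} a rigid class exists, and changing the twist by it gives $\omega=0$. Now make the weights pure. If $\EE\cM$ is still large, some rigid class $B_1+\gamma$ has no $\widehat w_{q_i}$ identically zero. Substituting $y\mapsto yz$ in \eqref{what} gives \eqref{cancel}, which contradicts Step 1. So $\EE\Sigma$ is large.

\medskip\noindent\textbf{Step 3: there is no counterexample with $c\ge2$ and $\omega\in C^3(E/W)$.}
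By Step 2 we may assume that the weights are pure and that $\EE\Sigma$ is large. We may then assume that $E\to\Delta$ has a section $\iota$. Choose $I$ to contain one index for each pair (class of $x_i$, $t_i$) that occurs.

A commutator of length $c$ in $N$ depends only on the classes of its entries in $N^{\mathrm{ab}}$. So the quotient of $N'$ by the diagonal copy of $W$ has class less than $c$. The differenced family is reduced with respect to this diagonal subgroup, and Lemma \ref{vdC} supplies a cochain $B$ with $\omega'-dB\in C^3(\Delta')$.

As $c\ge2$, we have $W\times W\subseteq N'$, and $dB$ is inflated from $E'/(W\times W)$. For $i\in I$, the factor $\widehat{w'}_{p_i}(b)$ is a constant multiple of
\[
\sum w_i(x,y)\,e\big(\partial B((x,1),(y,\tilde y))\big),
\]
summed over the tame pairs with a prescribed image in $\Delta'$. Replacing $y$ by $yz$ multiplies this non-zero sum by $e(t_i(z)+[(z,1),(x_i,1)]_B)$. Hence $t_i(z)+[(z,1),(x_i,1)]_B=0$. By the choice of $I$, this holds for all $i\in\mathcal I$.

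Let $B_1$ be the pull-back of $B$ along the homomorphism
\begin{equation}\label{embed}
E\to E',\qquad g\mapsto(g,\iota(gN)).
\end{equation}
Then $\omega-dB_1\in C^3(E/[N,N])$. So $B_1$ satisfies \eqref{cancel}, and this contradicts Step 1.

\medskip\noindent\textbf{Step 4: there is no counterexample with $c=1$ and $\omega$ additive.}
Write $N=A$. When $E=A\rtimes\Delta$, we write cochains on $A^j\rtimes\Delta$ as functions of the $j$ tautological cocycles $a,a',\dots$. Call $\omega$ \emph{additive} if $\omega=0$, or if $E=A\rtimes\Delta$, $\omega(0)=0$ and
\[
\omega(a+a')-\omega(a)-\omega(a')=dB_0(a,a')
\]
for some $B_0\in C^2(A^2\rtimes\Delta)$. By Step 2 we may assume that $E$ is split in either case. Subtracting cocycles, we may assume that $B_0(a,0)=B_0(0,a')=0$.

\smallskip\emph{A group law on points.} Define
\[
(a,\beta)(a',\beta')=(a+a',\ \beta+\beta'+B_0(a,a')).
\]
By Lemma \ref{cross}, a cocycle on $(A_1\oplus A_2)\rtimes\Delta$ that vanishes on both $A_j\rtimes\Delta$ is determined up to a coboundary by its pairing $[A_1,A_2]$. We apply this twice. The failure of associativity is a cocycle on $A^3\rtimes\Delta$ that vanishes when any one variable is zero. It is therefore a coboundary, and the points form a group. Next put
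\[
\xi(z,z')=[(z,0),(0,z')]_{B_0},\qquad s(z,z')=\xi(z,z')+\xi(z',z).
\]
Then $s$ is bilinear and equivariant, and $B_0(a,a')-B_0(a',a)$ is cohomologous to the cup product $s(a\cup a')$. Finally, \eqref{homotopy} applied to $B_0$ shows that right multiplication by a point commutes with conjugation by $A$.

For $q\notin S$ and $z\in A$, let $U_z$ be the point inflated from the unramified quotient with $F_q\mapsto\pi(F_q)z$. Here $\Delta$ is viewed as a subgroup of $E$. We have $U_zU_{z'}=U_{z+z'}$. Right translation by $U_z$ sends a Frobenian weight $w$ to the Frobenian weight
\begin{equation}\label{translate}
(x,y)\longmapsto w(x,yz)\,e\big(\partial B_0((x,0),\ y\cdot(0,z))\big),
\end{equation}
where $y$ is embedded in the first factor. By (c) we may assume that there are homomorphisms $t_i$ with
\[
w_i(PU_z)=e(t_i(z))\,w_i(P).
\]
Lemma \ref{shift}(a), applied to $s(a\cup a')$, then gives
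\[
w_i(U_zP)=e\big(t_i(z)+s(z,x_i)\big)\,w_i(P).
\]
We may also assume that $\EE\Sigma$ is large. Otherwise we pass to the family given by Step 2, split it, and take $B_0=0$.

\smallskip\emph{Differencing.} Choose $I$ to contain one index for each pair $(x_i,t_i)$ that occurs. On $E'=A^2\rtimes\Delta$ use the coordinates $(a,a')$ in which the two lifts are $a+a'$ and $a'$. Then $N'=0\oplus A$ and $\omega'=\omega(a)+dB_0$. The map $\pi'$ is a cocycle on $\Gamma_{S'}$ with values in $A$. Extend it to a point $Q=(\pi',\gamma_0)$, and change the twist of the differenced family by $B_0+\gamma_0$.

The new twist is zero. If the old weight at $v$ pairs $w$ with $\tilde w$, then the new weight at $(a',0)$ is $w(QP)\overline{\tilde w(P)}$, where $P$ is any point over $a'$. At $q_i$ we have $Q=U_z$ for some $z$, and the weight is
\begin{equation}\label{atq}
e\big(t_i(z)+s(z,x_i)\big)\,|w_i(P)|^2 .
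\end{equation}
This is unchanged by $P\mapsto PU_{z'}$, so the differenced family is reduced. Lemma \ref{vdC}, applied after this change of twist, supplies a rigid class $b=B+\gamma$ with $dB\in C^3(\Delta')$. By Lemma \ref{shift}(b), the pairing $\lambda(z,z')=[(z,0),(0,z')]_B$ is bilinear and equivariant.

At $p_i$ only the points $P=U_{z'}$ contribute. They have weight $e(t_i(z'))w_i(Q)$, and the inertia generator maps to $(x_i,0)$. Since $\widehat{w'}_{p_i}(b)\ne0$, Lemma \ref{shift}(a) gives
\begin{equation}\label{tlambda}
t_i(z')=\lambda(x_i,z').
\end{equation}
By the choice of $I$ this holds for all $i\in\mathcal I$.

For $i\notin I$, Lemma \ref{cheb} and \eqref{what} show that the large quantity $\EE\,\widehat{w'}_{q_i}(b)$ differs negligibly from
\[
\int w'_i\big((0,x_i),y\big)\,e\big(\partial B((0,x_i),y)\big)\,(1-\kappa\chi_1(y))\,dy,
\]
taken over the $y\in E'$ that form a tame pair with $(0,x_i)$. The character $\chi_1$ factors through $\Delta$. By \eqref{atq} and Lemma \ref{shift}, the substitution $y\mapsto y\cdot(z,0)$ multiplies the integral by $e(t_i(z)+s(z,x_i)+\lambda(z,x_i))$. This factor must be $1$. The $x_i$ with $i\notin I$ generate the $\Delta$-module $A$, so \eqref{tlambda} gives
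\[
s(z,z')+\lambda(z,z')+\lambda(z',z)=0\qquad\text{for all }z,z'\in A .
\]
Now replace $B_0$ by $B_0+\lambda(a\cup a')$. This adds $\lambda$ to $\xi$, and subtracts $\lambda(x_i,\cdot)$ from $t_i$. So we may assume that
\begin{equation}\label{szero}
s=0\quad\text{and}\quad t_i=0\text{ for all }i .
\end{equation}

\smallskip\emph{Simplifying the twist.} We return to the original family. Suppose that we change its twist by a cochain $B_1$ vanishing on $\Delta$, and replace $B_0$ by $B_0-B_1(a+a')+B_1(a)+B_1(a')$. This transports the group law, so it preserves \eqref{szero}. It replaces $\xi$ by $\xi-[\ ,\ ]_{B_1}$.

Let $x\in A$ have order $l$. Apply \eqref{shuffle} to $B_0$ and the elements $(jx,0)$, $(x,0)$, $(0,x)$, and sum over $j$ modulo $l$. We obtain
\[
l\,\xi(x,x)=\sum_{j\bmod l}\omega(x,jx,x),
\]
a familiar identity for the abelian cocycles of Eilenberg and Mac Lane. The right side is the value of $\omega$ on a generator of $H_3(\langle x\rangle,\ZZ)\cong\ZZ/l\ZZ$, so it is killed by $l$. Since $2\xi(x,x)=s(x,x)=0$, it vanishes for both even and odd $l$. Thus $\omega$ is a coboundary on every cyclic subgroup of $A$. By additivity it is a coboundary on $A$.

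Let $\Fil^j$ be the group of cochains on $E$ that depend on their last $j$ arguments only modulo $A$. By \cite[Chapter II]{HS53}, restricting the first $i$ arguments to $A$ gives
\begin{equation}\label{HS}
H^{i+j}(\Fil^j/\Fil^{j+1})\cong C^j(\Delta,H^i(A,\mu)).
\end{equation}
So after changing the twist we have $\omega\in\Fil^1$. Then $\omega$ vanishes when its last argument lies in $A$, and $dB_0$ vanishes when its last argument lies in $A^2$. In particular $\xi$ is bilinear, and it is skew-symmetric by \eqref{szero}. Applying Lemma \ref{shift}(a) to \eqref{translate}, and \eqref{homotopy} to $B_0$, we find for $g\in\Delta$ that
\begin{align}
w_i(x_i,yz)&=e(\xi(x_i,z))\,w_i(x_i,y),\label{wxi}\\
g^{-1}\xi(gz,gz')-\xi(z,z')&=\omega(z,z',g^{-1})-\omega(z',z,g^{-1}).\label{gxi}
\end{align}

Replacing $F_q$ by $F_q\sigma_q$ changes $y$ to $yx_i$. By Lemma \ref{shift}(a) it does not change $\partial\beta(\sigma_q,F_q)$. The weight at $q_i$ is independent of the choice of $F_{q_i}$ and is not identically zero, so \eqref{wxi} gives $\xi(x_i,x_i)=0$. The map $z\mapsto\xi(z,z)$ is a homomorphism, and it is equivariant by \eqref{gxi}. Hence $\xi$ is alternating.

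Since $\mu$ is divisible, the commutator identifies $H^2(A,\mu)$ with the alternating pairings. By \eqref{HS} there is thus a $B_1$ with $dB_1\in\Fil^1$ and $[\ ,\ ]_{B_1}=\xi$ on $A$. Changing the twist by it gives $\xi=0$. By \eqref{gxi}, the class of $\omega$ in $C^1(\Delta,H^2(A,\mu))$ now vanishes. A further change by a cochain in $\Fil^1$ gives $\omega\in\Fil^2$ and does not alter $\xi$. By \eqref{HS} again, $\omega-a\cup\theta\in C^3(\Delta)$ for some $\theta\in Z^2(\Delta,\widehat A)$. As $\omega(0)=0$, we have reached
\[
\omega=a\cup\theta,\qquad w_i(x,yz)=w_i(x,y)\quad(z\in A).
\]

Add to $S$ a choice of the $q_i$ for which $\Sigma\ne0$. By Lemma \ref{linear}, $\theta=-df$ with $f\in C^1(\Gamma_S,\widehat A)$. The restriction of $f$ to $R$ is an equivariant homomorphism, so $f$ factors through a bounded enlargement of $\Delta$. Change the twist by $a\cup f$. The twist becomes zero. Since $[A,A]_{a\cup f}=0$, Lemma \ref{shift}(a) shows that the weights remain invariant under $y\mapsto yz$. The family is now reduced, which contradicts Step 1.

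\medskip\noindent\textbf{Step 5: arbitrary twists.}
The group $N^3$ acts on functions $E^3\to\mu$ by left translation. Let $\mathfrak a$ be the augmentation ideal of $\ZZ[N^3]$. After changing $\omega$ by a coboundary, its $\ell$-primary part is inflated from the quotient of $E$ by the prime-to-$\ell$ part of $N$, for each $\ell\mid n$. The augmentation ideal of a finite $\ell$-group over $\ZZ/\ell^j\ZZ$ is nilpotent, so $\mathfrak a^l\omega=0$ for some $l\ge0$.

We use induction on $l$, for all families of class at most $c$. The case $l=0$ is $\omega=0$, which is covered by Steps 3 and 4. Suppose that there is a counterexample with $l\ge1$. By Step 2, $\EE\Sigma$ is large, and so we may assume that $E\to\Delta$ has a section.

Let $\mathfrak a'$ be the augmentation ideal of $\ZZ[N'^3]$ and let $u\in\mathfrak a'^{\,l-1}$. Its two projections $u_1,u_2\in\mathfrak a^{l-1}$ are congruent modulo $\mathfrak a^l$, because the two components of an element of $N'$ agree modulo $[N,N]$. So $u_1\omega=u_2\omega$. This function is killed by $\mathfrak a$, and hence it factors through $\Delta^3$. It follows that
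\[
u\omega'=\mathrm{pr}_1^*(u_1\omega)-\mathrm{pr}_2^*(u_2\omega)=0 .
\]
The theorem therefore holds for every differenced family. Lemma \ref{vdC} gives a cochain $B$ with $\omega''=\omega'-dB\in C^3(\Delta')$.

If $c\ge2$, pulling back along \eqref{embed} shows that $\omega$ is cohomologous to a cocycle on $E/[N,N]$. This contradicts Step 3. If $c=1$, we first change the twist by a cochain on $\Gamma_S$ so that $\omega(0)=0$. This does not affect $\omega'$. Then
\[
\omega(a+a')-\omega(a')-\omega''(a)=dB .
\]
Setting $a'=0$ shows that $\omega''$ is cohomologous to $\omega$. So $\omega$ is additive, which contradicts Step 4. The proof of Theorem \ref{average} is complete. \qed

\section{Proof of the main results}\label{sec7}

It suffices to prove Theorem \ref{local} when $\Psi=\prod_{v\in S_0}\Psi_v$ is a product of conjugacy classes. The contribution of $S_0$ to each $\inv_i$ is then constant. Rescaling the $X_i$ removes it, and accounts for the factors $H_v$ in \eqref{constant}. Let $\mathfrak c_0$ be \eqref{constant} without these factors.

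Let $\bn=(\fn_1,\dots,\fn_m)$ run over tuples of square-free, pairwise coprime ideals prime to $S_0$. Let $\Phi(\bn)$ be the number of admissible $\varphi$ that satisfy the conditions $\Psi$ and whose primes of type $\cC_i$ outside $S_0$ have product $\fn_i$. Put
\[
\rho(\mathbf X)=\frac1{X_1\cdots X_m}\sum_{\Nm\fn_i\le X_i}\Phi(\bn),\qquad L_i=\log X_i .
\]
We number the types so that $L_1\ge\dots\ge L_m$, and put $L_{m+1}=1$.

\begin{proposition}\label{compress}
For each $\varepsilon>0$ there is a $K>1$ with the following property. If $L_m$ is sufficiently large and $L_j\ge\max(\log L_1,L_{j+1})^K$, then
\[
\rho(\mathbf X)=\rho_j(X_{j+1},\dots,X_m)+O(L_j^{-1+\varepsilon}),
\]
where $\rho_j$ does not depend on $X_1,\dots,X_j$. Moreover, $\rho_m=\mathfrak c_0$.
\end{proposition}

\begin{proof}
Put $r=\lceil\log L_1\rceil+1$, $Y=\exp(r^{12})$, $J=\lceil\log r\rceil$ and $\cL=\{1,\dots,j\}$. Let $\Omega$ count prime factors. The constants $C$ below do not depend on $K$. We use the standard bound
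\begin{equation}\label{mean}
\sum_{\Nm\fn\le X}g(\fn)\ll\frac X{\log X}\exp\Big(\sum_{\Nm q\le X}\frac{g(q)}{\Nm q}\Big)
\end{equation}
for multiplicative $g\ge0$ that are supported on square-free ideals and bounded at primes.

\smallskip\emph{The model.} Let $\cL'\subseteq\cL$, and let $N$ be the subgroup generated by the $\cC_i$ with $i\in\cL'$. Let $\Pi$ be the set of $\bar\varphi\colon\Gamma\to G/N$ that are surjective on $\Gamma_{k'}$ and unramified outside $S_0$ and the $\fn_i$ with $i\notin\cL'$. Each $\bar\varphi\in\Pi$ defines a lifting problem with
\[
\pi=(\bar\varphi,\chi,\chi_1),\qquad\Delta=\pi(\Gamma),\qquad E=G\times_{G/N}\Delta,\qquad\omega=0 .
\]
There are finitely many possibilities for $(E,N,\chi)$. At each place $v$, let $w_v(\varphi,\beta)$ be $e_v(\beta)$ times the indicator function of the local condition imposed by $\Psi$ and $\bn$ on the map to $G$. Define
\[
\Phi_{\cL'}(\bn)=\sum_{\bar\varphi\in\Pi}\frac{|N|}{|\widehat N^\Gamma|}\sum_{b\text{ rigid}}\ \prod_v\widehat w_v(b).
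\]
Almost all factors are $1$, and $|\widehat w_v(b)|\le1$ unless $v$ lies in $S_0$ or divides some $\fn_i$. By \eqref{trivial} and Lemma \ref{rigid}, both $\Phi(\bn)$ and $\Phi_{\cL'}(\bn)$ are $O(C^{\Omega(\bn)})$.

\smallskip\emph{Boxes.} We compare the sums of $\Phi$ and $\Phi_{\cL}$. By \eqref{mean}, the tuples with $\Omega(\bn)>C_0r$ contribute $O(e^{-r}X_1\cdots X_m)$ to each, if $C_0$ is a large constant. On the remaining tuples both functions are at most $e^{O(r)}$. Since $\sum_{q\in\mathcal E}1/\Nm q\ll e^{-r^3/2}$, we may also discard the tuples involving a prime of $\mathcal E$.

Partition the good primes of norm in $(Y,2X_1]$ into consecutive blocks, extending the last if necessary. Divide the tuples into \emph{boxes} by fixing
\begin{itemize}
\item the ideals $\fn_i$ with $i>j$;
\item the prime factors of norm at most $Y$ of each $\fn_i$ with $i\le j$;
\item the number of prime factors of each $\fn_i$ with $i\le j$ in each block.
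\end{itemize}
If a box meets both the region $\Nm\fn_i\le X_i$ and its complement, then its tuples satisfy $\Nm\fn_i=X_i(1+O(re^{-r^3}))$ for some $i\le j$. By Weber's estimate for the number of ideals, such boxes contribute $O(e^{-r}X_1\cdots X_m)$. We discard them.

Consider one of the remaining boxes. Let $\cL'$ be the set of $i\le j$ for which $\fn_i$ has at least $J$ prime factors of norm greater than $Y$. Subdivide the box by also fixing the $\fn_i$ with $i\in\cL\setminus\cL'$. The number of fixed primes is then at most
\[
\Omega_0=\sum_{i>j}\Omega(\fn_i)+\sum_{i\le j}\Omega_{\le Y}(\fn_i)+mJ,
\]
where $\Omega_{\le Y}$ counts the prime factors of norm at most $Y$.

Let $S$ consist of $S_0$, $S_1$ and the fixed primes. At a varying prime of type $\cC_i$, the weight is the Frobenian weight $w(x,y)=1_{x\in\cC_i}$. By Lemma \ref{adm}, $\Phi(\bn)$ is the sum over $\bar\varphi\in\Pi$ of the corresponding quantities $\Sigma$. Theorem \ref{average} and Lemma \ref{onlyrigid} now show that the mean of $\Phi-\Phi_{\cL'}$ on the subdivided box is negligible. This holds uniformly, since the worst box and the worst $\bar\varphi$ for each $r$ form finitely many families. It settles the boxes with $\cL'=\cL$.

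Suppose that $\cL'\ne\cL$. In both $\Phi_{\cL'}$ and $\Phi_\cL$, a varying prime $q$ of type $\cC_i$ satisfies $|\widehat w_q(b)|\le\widehat w_q(0)$. The right side is the value at $F_q$ of the permutation character of $\Delta$ on the set of $N$-conjugacy classes in $\cC_i$. This action is transitive, because $\bar\varphi$ is surjective on $\Gamma_{k'}$. The multiplicity of $\chi_1$ in it is non-negative, and $\kappa\ge0$. So by Lemma \ref{cheb} the mean of $\widehat w_q(0)$ on a block is at most $1+O(e^{-r^3})$. The means of $|\Phi_{\cL'}|$ and $|\Phi_\cL|$ are therefore $O(C^{\Omega_0})$, and hence so is the mean of $\Phi$.

In such a box, some $\fn_i$ with $i\le j$ has fewer than $J$ prime factors of norm greater than $Y$. We detect this with the majorant $(\varepsilon/2)^{\Omega(\fn_i)-\Omega_{\le Y}(\fn_i)-J}$, assuming as we may that $\varepsilon<1$. By \eqref{mean}, these boxes contribute
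\[
\ll(rL_{j+1})^{O_\varepsilon(1)}L_j^{-1+\varepsilon/2}X_1\cdots X_m\ll L_j^{-1+\varepsilon}X_1\cdots X_m
\]
when $K$ is large. Thus we may replace $\Phi$ by $\Phi_\cL$ in the definition of $\rho(\mathbf X)$.

\smallskip\emph{Summing the model.} Take $\cL'=\cL$. Fix the $\fn_i$ with $i>j$, a map $\bar\varphi\in\Pi$ and a rigid class $b$. Let $S$ consist of $S_0$, $S_1$ and the primes dividing these $\fn_i$. The generating series of $\prod_v\widehat w_v(b)$ in $\fn_1,\dots,\fn_j$ has the form considered in Lemma \ref{ideals}, with $\psi_i$ given by \eqref{what}.

Choose $x_i\in\cC_i$. By \eqref{residue}, $\psi_i$ is the character of the $N$-invariants in the representation of $E_S$ induced from the character $e(\partial b(x_i,\cdot))$ of the stabilizer of $x_i$. So $\psi_i$ is zero or induced from a linear character. It contains the trivial character exactly when $\partial b(x_i,\cdot)=0$.

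We have $D\ll e^{r^5}X_{j+1}^m$. Summed over the fixed data, the error terms of Lemma \ref{ideals} contribute $(e^{r^5}X_{j+1})^{O(1)}X_j^{-\delta}$ to $\rho(\mathbf X)$. This is $O(L_j^{-1})$ when $K$ is large.

Only the classes with $\partial b(x_i,\cdot)=0$ for all $i\le j$ contribute to the main term. By Lemma \ref{shift}, they satisfy $[\ker(\bar\varphi,\chi),N]_b=0$. They are therefore already rigid when $\chi_1$ is omitted from $\pi$. By Lemma \ref{rigid}, neither the set of these classes nor the limits $\varrho$ depend on $r$. Summing the main terms gives a function $\rho_j$ of $X_{j+1},\dots,X_m$ alone.

Finally let $j=m$, so that $N=G$. Lemmas \ref{shift} and \ref{cross} show in the same way that the classes in $\cB_G$ are inflated from $G\times\chi(\Gamma)$, and that they are exactly the contributing classes, normalized to vanish on $\Gamma$. In particular $\cB_G$ is finite. For each of them $\psi_i=f_i$. Summing over $b\in\cB_G$ and using orthogonality of characters gives $\rho_m=\mathfrak c_0$.
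\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Suppose first that $L_m$ is large. For $j=1,\dots,m$ in turn, we arrange that $L_1\le L_j^{K^{j-1}}$, without changing $L_j,\dots,L_m$. For $j=1$ there is nothing to do. Suppose that this has been arranged for some $j<m$. If $L_j\le L_{j+1}^K$, it holds for $j+1$ as well.

Otherwise, replace each of $L_1,\dots,L_j$ by $L_{j+1}^K$. For both the old and the new tuple we have $(\log L_1)^K\le(K^m\log L_j)^K\le L_j$. So Proposition \ref{compress} applies to both, with the same value of $\rho_j$. The replacement therefore changes $\rho$ by $O(L_m^{-1+\varepsilon})$.

At the end $L_1\le L_m^{K^{m-1}}$. Proposition \ref{compress} with $j=m$ then gives $\rho=\mathfrak c_0+O(L_m^{-1+\varepsilon})$. If $L_m$ is bounded, it is enough to show that $\rho\ll1$. This follows by increasing the small $X_i$ to a large constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
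Once every $\delta X_i$ is large, each $\varphi$ in Conjecture \ref{conj} has every type at a prime not dividing $n$. By Lemma \ref{adm} it is admissible. Inclusion--exclusion in Theorem \ref{main} gives the conjecture with $C=(1-\delta)^m\mathfrak c(k,G)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Fix the conjugacy classes at $S_0$. We must sum $\Phi(\bn)$ over $\prod_i\Nm\fn_i\le X$. Fix $\eta>0$. By Theorem \ref{local}, the sum over $y_i<\Nm\fn_i\le(1+\eta)y_i$ is $(\mathfrak c_0+o(1))\eta^m\prod_iy_i$ as $\min_iy_i\to\infty$. Applying the bound $\rho\ll1$ to dyadic ranges shows that the tuples with some $\Nm\fn_i$ below a fixed constant contribute $o(X(\log X)^{m-1})$. The region $t_i\ge1$, $\prod_it_i\le X$ has volume $\sim X(\log X)^{m-1}/(m-1)!$. Let $\eta\to0$, rescale $X$ by the contribution of $S_0$, and sum over the conjugacy classes.
\end{proof}

\section{The leading constant}\label{sec8}

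We explain how \eqref{constant} relates to the framework of Loughran and Santens. Nothing above depends on this section.

Modulo constant classes, $\Br BG$ is $H^2(G\times\Gamma,\mu)/H^2(\Gamma,\mu)$. By \eqref{residue}, the vanishing of $\partial b(x,\cdot)$ says that the orbit of $x$ lifts bijectively to an orbit in the extension defined by $b$. This is the criterion of \cite[Lemma 6.10]{LS24} for $b$ to be unramified along that orbit. Hence $\cB_G$ is the unramified Brauer group of $BG$ modulo $\Br k$.

The sum and the limit in \eqref{constant} together give the Tamagawa measure $\tau$ of the part of the Brauer--Manin set cut out by $\Psi$. Therefore
\[
\frac{\mathfrak c(\Psi)}{|G|}=\alpha^*\cdot\beta\cdot\tau,\qquad\alpha^*=\frac1{|\Hom(G,k^\times)|},\qquad\beta=|\cB_G| .
\]
This is the multi-height form of the prediction of \cite{LS24} that is described for $D_4$ in \cite[\S7]{HZ25}. The factor $1/(m-1)!$ of the single-height prediction reappears in Corollary \ref{cor2}.

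For $G=D_4$ and $k=\QQ$, take $S_0=\{2,\infty\}$. By \cite[\S7]{HZ25} we have $\cB_G=0$, there are $6$ homomorphisms at the real place, and there are $288$ at $2$. Formula \eqref{constant} gives
\[
\mathfrak c(\QQ,D_4)=\frac84\cdot\frac68\cdot\frac{288}8\cdot\frac1{2^4}\prod_{p>2}\Big(1-\frac1p\Big)^4\Big(1+\frac4p\Big)
=\frac{27}8\prod_{p>2}\Big(1-\frac1p\Big)^4\Big(1+\frac4p\Big),
\]
which is the constant found by Hansen and Zanoli.

\end{document}
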